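\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\ord}{ord}

\title{The converse of the Lagrange--Dirichlet theorem\\ for analytic and subanalytic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study mechanical systems whose kinetic energy is analytic and whose potential is analytic, or more generally subanalytic with a Lipschitz gradient. We prove that an equilibrium is Lyapunov stable if and only if it is a strict local minimum of the potential. In particular, non-strict local minima are unstable in every dimension, however singular the set of minimizers may be. The proof constructs a formal trajectory that leaves the equilibrium and shows that true motions track it over consecutive finite horizons.
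\end{abstract}

\section{Introduction}
Consider the equation of motion of the Lagrangian $\frac12\langle G(x)\dot x,\dot x\rangle-U(x)$, namely
\begin{equation}\label{eq:motion}
G(x)\ddot x+\Gamma_x(\dot x)=-\nabla U(x),
\end{equation}
where $\Gamma_x(v):=(G'(x)v)v-\frac12\nabla_x\langle G(x)v,v\rangle$. Throughout, $G$ and $U$ are defined near $0\in\R^n$, the matrix $G(x)$ is symmetric positive definite and analytic in $x$, and $U$ is subanalytic with a Lipschitz gradient and $\nabla U(0)=0$. This covers every equilibrium of an analytic potential.

The Lagrange--Dirichlet theorem says that $0$ is stable if it is a strict local minimum of $U$. The converse fails for $C^\infty$ potentials \cite{wintner}. Whether it holds for analytic ones is a question that goes back to Lyapunov \cite{lyapunov} and appears, for isolated critical points, in Arnold's list \cite[Problem 1971-4]{arnold}. Equilibria that are not local minima were treated by Palamodov \cite{pal95}. To the best of our knowledge, the case of non-strict local minima has remained open for $n\geqslant3$ (see Section \ref{sec:lit}).

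We prove the converse in full (Theorem \ref{thm:main}). One argument handles both cases, and it relies on no earlier instability theorem. If the equilibrium is not a local minimum, the argument also produces a motion that converges to it (Corollary \ref{cor:asymptotic}). Table \ref{tab} compares these results with earlier ones.

\begin{table}[ht]
\centering
\caption{Assumptions under which instability is proved.}\label{tab}
\smallskip
\begin{tabular}{|p{2.9cm}|p{6.4cm}|p{4cm}|}
\hline
Equilibrium & Literature & This paper\\ \hline
Not a local minimum & $U$ analytic \cite{pal95,burgos} & $U$ subanalytic\\ \hline
Non-strict local minimum & $U$ analytic and $n=2$ \cite{laloy}; certain potentials minimized on a hypersurface \cite{bmp}; solvability of an auxiliary equation \cite{bp} & $U$ subanalytic, any $n$, any set of minimizers\\ \hline
\end{tabular}
\end{table}

Our strategy has a parallel in the work of Josz and Lai \cite{joszlai} on first-order methods with constant step size. They show that the iterates follow a trajectory of an idealized system over one finite horizon, uniformly in the starting time. They then restart this approximation indefinitely, and tame geometry supplies a margin that absorbs the error made at each restart. We use a similar scheme to prove instability. Our horizon is the time needed for the distance to the equilibrium to be multiplied by $\ee$. Over one horizon, tameness limits the growth of the tracking error to a fixed factor, no matter how stiff the potential is (Proposition \ref{prop:track}). The margin comes from a reference curve that solves the idealized system to an arbitrarily high order (Proposition \ref{prop:formal}).

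Section \ref{sec:lit} discusses earlier work. Section \ref{sec:main} states the two propositions and derives the main results from them. Sections \ref{sec:track} and \ref{sec:formal} prove the propositions.

\section{Literature review}\label{sec:lit}
Lyapunov \cite{lyapunov} proved instability when the Hessian of $U$ has a negative eigenvalue, and Chetaev \cite{chetaev} did so for homogeneous potentials without a minimum. Hagedorn \cite{hagedorn} treated strict local maxima by a variational method. Kozlov and Palamodov \cite{kp} constructed motions asymptotic to the equilibrium from formal series, provided that the first nonzero Taylor form of $U$ takes a negative value. Kozlov \cite{kozlov} conjectured that such motions exist whenever an analytic potential has no local minimum at the equilibrium. Palamodov \cite{pal95} approached instability for arbitrary analytic potentials without a local minimum by building a Chetaev function through resolution of singularities; see also \cite{pal20} and the preprint of Burgos \cite{burgos}. We do not claim instability in that case as new when $U$ is analytic.

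At a non-strict local minimum, conservation of energy rules out asymptotic motions, and there is no region of negative potential to work in. Laloy and Peiffer \cite{laloy} settled the analytic case with two degrees of freedom. Burgos, Maderna, and Paternain \cite{bmp} proved instability for a class of potentials minimized on a hypersurface. Burgos and Paternain \cite{bp} gave a criterion that requires a smooth solution of an auxiliary linear partial differential equation. After a change of time, motions of small energy are motions under a strong constraining force, as studied by Rubin and Ungar \cite{rubin} and Takens \cite{takens}. This explains the difficulty. Singularities of the set of minimizers can transfer energy to transverse oscillations, and these can push the motion back toward the equilibrium.

Several of our tools have precedents. Lipschitz vector fields along which a subanalytic function has a bounded logarithmic derivative appear in the work of Parusi\'nski \cite{parusinski}. We need them uniformly in parameters, and obtain them from the selection theorem of Fefferman and Shvartsman \cite{fs}. Our Lyapunov function is a modulated energy in the sense of Brenier \cite{brenier}. The use of formal series follows \cite{kp}, although we compute their terms by proximal steps. Lemma \ref{lem:leftfinite} is in the spirit of results on the exponents of series solutions of differential equations \cite{gs,mr}.

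\section{Instability of equilibria}\label{sec:main}
We write $\|\cdot\|$ for the Euclidean norm and $B$ for the closed unit ball of $\R^n$.

\begin{definition}
The equilibrium $0$ is stable if for every $\epsilon>0$ there is $\delta>0$ such that every solution of \eqref{eq:motion} with $\|x(0)\|+\|\dot x(0)\|\leqslant\delta$ satisfies $\|x(T)\|+\|\dot x(T)\|\leqslant\epsilon$ for all $T\geqslant0$.
\end{definition}

We call a set or a function \emph{definable} if it is globally subanalytic, that is, definable in the o-minimal structure $\R_{\mathrm{an}}$. We use cell decomposition and definable choice freely \cite{vdd}. We restrict $G$ and $U$ to a small closed ball around $0$ and extend them by zero, so that they are definable.

Let $\HH$ be the field of Hahn series $x=\sum_{\nu\in\mathbb{Q}}x_\nu t^\nu$ with real coefficients and well-ordered support, ordered by the sign of the leading coefficient. Let $\ord x$ be the least exponent occurring in a series or vector of series $x$, with $\ord 0=\infty$. For $\nu\in\R$ we write $x=O(t^\nu)$ if $\ord x\geqslant\nu$, and we call $x$ \emph{infinitesimal} if $\ord x>0$. Convergence $x^k\to x$ in $\HH$ means that $\ord(x^k-x)\to\infty$. The derivation $D:=t\,d/dt$ acts termwise and does not decrease the order.

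Let $\PP\subset\HH$ be the field of convergent Puiseux series. Its closure $\LL$ consists of the series with finitely many terms below each real exponent. The field $\LL$ is stable under $D$ and under analytic functions of infinitesimal arguments.

\begin{fact}[\cite{dmm,dm}]\label{fact:hahn}
The field $\HH$ is an elementary extension of $\R_{\mathrm{an}}$, where analytic functions are evaluated at infinitesimals by their Taylor series. Thus definable sets and functions extend to $\HH$ and keep their first-order properties. Definable functions map $\PP^m$ into $\PP$, and the germs at $0^+$ of definable functions of one variable are the elements of $\PP$. A point of $\PP^m$ lies in a definable set if and only if its values at all small real $t>0$ do.
\end{fact}

We first state the approximation property over one horizon.

\begin{definition}
A function $f:[0,1]\to\R$ is $A$-slow if it is $C^2$ with $|f'|\leqslant A|f|$ and $|f''|\leqslant A^2|f|$. Given a finite set $\cG$ of functions on $\R^m$, a path $P:[0,1]\to\R^m$ is $(\cG,A)$-slow if $g\circ P$ is $A$-slow for every $g\in\cG$.
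\end{definition}

\begin{proposition}\label{prop:track}
Let $\Omega\subset\R^m$ be open and definable, and let $h_0,h_1$ be definable $C^1$ functions on a neighborhood of $B\times\Omega$. There is a finite set $\cG$ of definable functions on $\R^m$ such that for every $A\geqslant1$ there is $C\geqslant1$ with the following property.

Let $P:[0,1]\to\Omega$ be $(\cG,A)$-slow, let $\kappa,\eta\geqslant0$, and let $\bar s\in(0,1]$. Let $y:[0,\bar s]\to B$ be $C^2$, and let $M$ be a $C^1$ path of symmetric matrices with $A^{-1}I\preceq M\preceq AI$ and $\|M'\|\leqslant A$. Suppose that, with $h_0,h_1$ evaluated at $(y(s),P(s))$,
\begin{equation}\label{eq:hyp}
h_0\geqslant0,\quad h_1\geqslant-\eta^2,\quad \|My''+\kappa\nabla_yh_0+\nabla_yh_1\|\leqslant A(\|y\|+\|y'\|)+\eta
\end{equation}
on $[0,\bar s]$. Then $E:=\|y\|^2+\|y'\|^2+\kappa h_0+|h_1|$ satisfies $E(s)\leqslant C(E(0)+\eta^2)$ on $[0,\bar s]$.
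\end{proposition}

We next describe the curve to be tracked. After a linear change of coordinates and the addition of a constant, $G(0)=I$ and $U(0)=0$. If $0$ is not a strict local minimum, then we are in one of two cases, and we define a function $w$ accordingly.
\begin{itemize}
\item[(I)] $U\geqslant0$ near $0$, and $0$ is not isolated in $Z:=U^{-1}(0)$. Let $w:=1/2$ on $Z$ and $w:=0$ elsewhere.
\item[(II)] $U$ takes negative values arbitrarily close to $0$. Let $w:=-U$.
\end{itemize}
The function $w$ will be the kinetic energy of the reference curve. It is definable, it is upper semicontinuous near $0$, and its maximum on each small sphere is positive. Multiplying $U$ by a positive constant only rescales time. By Fact \ref{fact:hahn} we may therefore assume that
\begin{equation}\label{eq:sphere}
\max_{\|x\|=\rho}w(x)=\tfrac12\rho^\mu\big(1+O(\rho^\beta)\big)\quad\text{as }\rho\searrow0,
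\end{equation}
with $\mu,\beta\in\mathbb{Q}$ and $\beta>0$. We have $\mu=0$ in case (I) and $\mu\geqslant2$ in case (II).

Replace the time $T$ by a variable $t>0$ with $dt/dT=\sigma(t)>0$, and let $b:=D\sigma/\sigma-1$. The equation of motion for the potential $\kappa U$, where $\kappa>0$, becomes
\begin{equation}\label{eq:logtime}
G(x)(D^2x+bDx)+\Gamma_x(Dx)+\frac{t^2}{\sigma^2}\,\kappa\nabla U(x)=0.
\end{equation}
Now let $\gamma=(t,tz)\in\HH^n$ be such that $z\in\HH^{n-1}$ and $u:=\frac12-t^{-\mu}w(\gamma)$ are infinitesimal. Define $\sigma>0$ in $\HH$ and $p\in\HH^n$ by
\begin{gather}
\frac{\sigma^2}{2t^2}\langle G(\gamma)D\gamma,D\gamma\rangle=w(\gamma),\label{eq:sigma}\\
G(\gamma)(D^2\gamma+bD\gamma)+\Gamma_\gamma(D\gamma)+\frac{t^2}{\sigma^2}\,p=0.\label{eq:p}
\end{gather}
Thus $-p$ is the force needed to travel along $\gamma$ with kinetic energy $w(\gamma)$. Observe that $t^{-\mu/2}\sigma-1$ is infinitesimal and that $p=O(t^{\mu-1})$. Differentiating \eqref{eq:sigma} gives the energy balance
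\begin{equation}\label{eq:balance}
\langle p,D\gamma\rangle+D(w(\gamma))=0.
\end{equation}

\begin{definition}\label{def:escape}
Such a $\gamma$ is a formal escape trajectory if $z\in\LL^{n-1}$, $u\in\LL$, and there are real numbers $\lambda>0$ and $r\in(0,1]$ such that
\begin{equation}\label{eq:slice}
w(\gamma)-w(x)-\langle p,x-\gamma\rangle\geqslant-\frac\lambda2\,t^{\mu-2}\|x-\gamma\|^2
\end{equation}
for all $x=(t,t\zeta)\in\HH^n$ with $\|\zeta\|\leqslant r$. Its parameter is $P:=(t,\gamma,p,\sigma)\in\LL^{2n+2}$.
\end{definition}

Within the hyperplane $x_1=t$, inequality \eqref{eq:slice} says that $p$ is a proximal normal to $Z$ in case (I), and a proximal subgradient of $U$ in case (II).

\begin{proposition}\label{prop:formal}
In both cases, a formal escape trajectory exists after an orthogonal change of coordinates.
\end{proposition}

Two lemmas turn this formal object into real curves. The first preserves the orders of finitely many given functions. The second extends \eqref{eq:slice} beyond the hyperplane.

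\begin{lemma}\label{lem:approx}
Let $P$ be the parameter of a formal escape trajectory, and let $\cG$ be a finite set of definable functions on $\R^{2n+2}$. There are $P^k=(t,\gamma^k,p^k,\sigma^k)\in\PP^{2n+2}$ converging to $P$ such that:
\begin{enumerate}
\item $\gamma^k_1=t$, and $P^k$ satisfies \eqref{eq:slice} with the same $\lambda$ and $r$;
\item $\ord g(P^k)=\ord g(P)$ for all $g\in\cG$, and $w(\gamma^k)\to w(\gamma)$;
\item the left-hand sides $\varepsilon_1^k$ and $\varepsilon_2^k$ of \eqref{eq:p} and \eqref{eq:balance}, computed for $P^k$, converge to $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a cell decomposition of $\R^{2n+2}$ compatible with the definable conditions in item 1 and with the zero sets of the functions in $\cG$. Choose it so that these functions and $w(\gamma)$ are continuous on each cell. A coordinate projection $\pi$ maps the cell containing $P$ homeomorphically onto an open set. It retains the first coordinate because $t$ is not a real number. The truncations of $\pi(P)$ are finite sums converging to $\pi(P)$, so they eventually lie in this open set. Let $P^k$ be their preimages in the cell. These belong to $\PP^{2n+2}$ by Fact \ref{fact:hahn}, and all assertions follow by continuity after discarding finitely many $k$.
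\end{proof}

\begin{lemma}\label{lem:full}
There is $\Lambda>0$, depending only on the formal escape trajectory, with the following property. Let $(P^k)$ be as in Lemma \ref{lem:approx} and let $N\in\mathbb{N}$. For every large $k$, the real curve $P^k(t)=(t,\gamma,p,\sigma)$ satisfies, for all small $t>0$ and all $\|y\|\leqslant r/4$,
\begin{equation}\label{eq:full}
\frac{w(\gamma)-w(\gamma+ty)-t\langle p,y\rangle}{\sigma^2}+\Lambda\|y\|^2\geqslant-\frac12(t/\ee)^{2N}.
\end{equation}
\end{lemma}
\begin{proof}
For large $k$ and small $t$ we have $\|d\gamma/dt\|\leqslant2$, $\sigma^2\geqslant t^\mu/2$, and $\|Dp\|\leqslant C_0t^{\mu-1}$, where $C_0$ depends only on $P$. Let $x:=\gamma(t)+ty$. Then $x_1\in[3t/4,5t/4]$, and $x=(x_1,x_1\zeta)$ with $\|\zeta\|\leqslant r$ if $t$ is small. For $\tau$ between $t$ and $x_1$ we have $|\tau-t|\leqslant t\|y\|$ and $\|x-\gamma(\tau)\|\leqslant3t\|y\|$.

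Let $\chi(\tau):=\langle p(\tau),x-\gamma(\tau)\rangle-w(\gamma(\tau))$. Inequality \eqref{eq:slice} at $\tau=x_1$ gives
\[
-w(x)\geqslant\chi(x_1)-\tfrac92\lambda\,x_1^{\mu-2}t^2\|y\|^2 .
\]
Moreover $\tau\chi'(\tau)=\langle Dp(\tau),x-\gamma(\tau)\rangle-\varepsilon_2^k(\tau)$. Hence
\[
-w(x)-\chi(t)\geqslant-C_1t^\mu\|y\|^2-\sup_{[3t/4,5t/4]}|\varepsilon_2^k|,
\]
where $C_1$ depends only on $C_0,\lambda,\mu$. Divide by $\sigma^2$, let $\Lambda:=2C_1$, and take $k$ so large that $\ord\varepsilon_2^k>2N+\mu$.
\end{proof}

\begin{theorem}[Converse of the Lagrange--Dirichlet theorem]\label{thm:main}
Let $G$ be analytic and let $U$ be subanalytic with a Lipschitz gradient near $0$. The equilibrium $0$ of \eqref{eq:motion} is stable if and only if it is a strict local minimum of $U$.
\end{theorem}
\begin{proof}
Sufficiency is the Lagrange--Dirichlet theorem. Suppose that $0$ is not a strict local minimum. Let $P$ be the parameter given by Proposition \ref{prop:formal}, and let $\Lambda$ be given by Lemma \ref{lem:full}.

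\emph{Step 1: the error equation.} Let $\Omega$ be the set of $(t,\gamma,p,\sigma)\in\R^{2n+2}$ such that $t,\sigma>0$ and $t,\|\gamma\|$ are less than a small constant. Define
\begin{align*}
&h_0:=\frac{U(\gamma+ty)}{\sigma^2},&&h_1:=-\frac{t\langle p,y\rangle}{\sigma^2}+\Lambda\|y\|^2&&\text{in case (I)},\\
&h_0:=0,&&h_1:=\frac{U(\gamma+ty)-U(\gamma)-t\langle p,y\rangle}{\sigma^2}+\Lambda\|y\|^2&&\text{in case (II)}.
\end{align*}
Proposition \ref{prop:track} provides a set $\cG$, and Lemma \ref{lem:approx} then provides curves $P^k$. We take $k$ large and drop it from the components of $P^k$. In case (I) we have $w(\gamma)=1/2$, so that $\gamma(t)\in Z$. In both cases $h_0$ and $h_1$ therefore vanish at $y=0$.

We use the time $s=\log t$, so that $D=d/ds$. A nonzero $f\in\PP$ satisfies $Df/f\to\ord f$ and $D^2f/f\to(\ord f)^2$ as $t\searrow0$. By item 2 of Lemma \ref{lem:approx}, there is thus a constant $A$, \emph{independent of $k$}, such that $P^k$ is $(\cG,A)$-slow on each unit interval of $s$ on which $t$ is small enough.

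Let $x=\gamma+ty$ solve \eqref{eq:logtime}, where $\kappa=1$ in case (II) and $\kappa>0$ is arbitrary in case (I). Then
\[
Dx=D\gamma+t(y+Dy),\qquad D^2x=D^2\gamma+t(y+2Dy+D^2y).
\]
For small $t$ we have $\|D\gamma\|,\|D^2\gamma\|\leqslant2t$ and $|b|\leqslant\mu+2$. Subtract from \eqref{eq:logtime} the identity defining $\varepsilon^k_1$, and divide by $t$. Since $\kappa\nabla_yh_0+\nabla_yh_1=t(\kappa\nabla U(x)-p)/\sigma^2+2\Lambda y$, we obtain
\begin{equation}\label{eq:error}
\|G(x)D^2y+\kappa\nabla_yh_0+\nabla_yh_1\|\leqslant A(\|y\|+\|Dy\|)+\|\varepsilon_1^k\|/t
\end{equation}
as long as $\|y\|,\|Dy\|\leqslant1$. Here $A$ has been enlarged independently of $k$ and $\kappa$. We enlarge it further so that $M:=G(x)$ satisfies the bounds in Proposition \ref{prop:track}.

\emph{Step 2: the constants.} Let $C$ be the constant that Proposition \ref{prop:track} associates with $A$. Choose $N\geqslant1$ such that $\ee^{2N}\geqslant2C$. Then fix $k$ so large that Lemma \ref{lem:full} applies and $\ord\varepsilon_1^k>N+1$. Finally, fix $t_0>0$ with $t_0^N<r/4$ such that \eqref{eq:full}, the estimates of Step 1, and the bound $\|\varepsilon_1^k\|/t\leqslant(t/\ee)^N$ hold on $(0,t_0]$. Let $t_j:=\ee^{-j}t_0$.

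Given $J\geqslant1$, let $x$ be the solution of \eqref{eq:logtime} with $y=Dy=0$ at $t=t_J$. We claim that
\begin{equation}\label{eq:lower}
h_1\geqslant-(t/\ee)^{2N}\quad\text{along $x$, as long as $t\in[t_J,t_0]$ and $\|y\|\leqslant r/4$,}
\end{equation}
provided that $\kappa$ is large enough in case (I). In case (II) this follows directly from \eqref{eq:full}. In case (I), consider the continuous function $h_1+(t/\ee)^{2N}$ on the compact set of such pairs $(t,y)$. By \eqref{eq:full} it is positive where $U(\gamma+ty)=0$, hence also where $U(\gamma+ty)\leqslant\theta$ for some $\theta>0$. Since $x$ starts in $Z$, conservation of energy bounds $\kappa U(x)$ by the initial kinetic energy, which does not depend on $\kappa$. So \eqref{eq:lower} holds for some $\kappa\geqslant J$, which we fix.

\emph{Step 3: restarting the approximation.} We show, for $j=J-1,\ldots,0$, that $x$ is defined on $[t_{j+1},t_j]$ and that
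\begin{equation}\label{eq:induction}
E\leqslant t_j^{2N}\quad\text{on }[t_{j+1},t_j].
\end{equation}
At $t=t_{j+1}$ we have $E\leqslant t_{j+1}^{2N}$, either by induction or because $E=0$ at $t_J$. As long as $t\leqslant t_j$ and $\|y\|,\|Dy\|\leqslant r/4$, inequalities \eqref{eq:error} and \eqref{eq:lower} give \eqref{eq:hyp} with $\eta:=t_{j+1}^N$. Proposition \ref{prop:track} then yields
\[
E\leqslant2Ct_{j+1}^{2N}\leqslant t_j^{2N}<(r/4)^2 .
\]
Thus $\|y\|$ and $\|Dy\|$ never reach $r/4$, the solution extends to $t_j$, and \eqref{eq:induction} holds.

At $t=t_0$ we get $x_1\geqslant3t_0/4$, and $t_0$ does not depend on $J$. Return to the time $T$, with $T=0$ at $t_J$. The curve $T\mapsto x(T/\sqrt\kappa)$ solves \eqref{eq:motion}. It starts at $\gamma(t_J)$ with speed at most $2\sigma(t_J)/\sqrt\kappa$. As $J\to\infty$ we have $\gamma(t_J)\to0$. The initial speed also tends to $0$, because $\sigma\to1$ and $\kappa\geqslant J$ in case (I), while $\sigma\to0$ in case (II). Hence $0$ is not stable.
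\end{proof}

The same construction gives the asymptotic motions conjectured in \cite{kozlov}.

\begin{corollary}[Asymptotic motions]\label{cor:asymptotic}
If $0$ is not a local minimum of $U$, then \eqref{eq:motion} has a nonconstant solution such that $(x(T),\dot x(T))\to0$ and $x(T)/\|x(T)\|$ converges as $T\to\infty$.
\end{corollary}
\begin{proof}
We are in case (II). By \eqref{eq:induction}, the values of $(y,Dy)$ at $t_0$ converge along a subsequence as $J\to\infty$. Continuous dependence on initial data gives a solution of \eqref{eq:logtime} on $(0,t_0]$ with $\|y\|,\|Dy\|\leqslant(\ee t)^N$. As $t\searrow0$, it satisfies $x/t\to(1,0,\ldots,0)$ and $\dot x=\sigma Dx/t\to0$. Moreover $T=\int dt/\sigma\to-\infty$, since $\mu\geqslant2$. It remains to reverse time.
\end{proof}

\section{Approximation of motions over a finite horizon}\label{sec:track}
To prove Proposition \ref{prop:track}, we construct a Lipschitz velocity field that carries $h_0$ and $h_1$ along as the parameter moves, up to bounded factors. We rely on the subanalytic preparation theorem and on the finiteness principle for Lipschitz selections.

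\begin{fact}[\cite{parusinski,lr,miller}]\label{fact:prep}
Let $\cH$ be a finite set of definable functions of $(P,y)\in\R^m\times\R$. There is a finite partition of $\R^{m+1}$ into definable graphs $\{P\in S,\ y=\varphi(P)\}$ and bands $\{P\in S,\ \varphi_1(P)<y<\varphi_2(P)\}$, where $\varphi_1\equiv-\infty$ or $\varphi_2\equiv\infty$ is allowed, with the following property. For each band there is a definable $\theta:S\to\R$, with $\theta\leqslant\varphi_1$ on $S$ or $\theta\geqslant\varphi_2$ on $S$, such that on the band every $h\in\cH$ has the form
\[
h=\psi_0\,\Phi(\psi_1,\ldots,\psi_l),\qquad\psi_i=a_i(P)\,|y-\theta(P)|^{r_i}.
\]
Here the $a_i$ are definable, the $r_i$ are rational, $(\psi_1,\ldots,\psi_l)$ is bounded, and $\Phi$ is analytic and positive near the closure of its image.
\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{fs}}]\label{fact:selection}
Let $K$ assign a nonempty compact convex subset of $\R^n$ to each point of a metric space. Suppose that the restriction of $K$ to every set of at most $2^n$ points has an $L$-Lipschitz selection. Then $K$ has a $c_nL$-Lipschitz selection, where $c_n$ depends only on $n$.
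\end{fact}

\begin{lemma}\label{lem:lift}
Let $\cH$ be a finite set of definable functions on $\R^{m+1}$. There are a finite set $\cG$ of definable functions on $\R^m$ and $c>0$ with the following property. For every $(\cG,A)$-slow path $P$, every $s_0\in[0,1]$, and every $y_0\in\R$, there is $y:[0,1]\to\R$ such that $y(s_0)=y_0$ and $(P,y)$ is $(\cH,cA)$-slow.
\end{lemma}
\begin{proof}
By Gronwall's inequality, a slow function vanishes everywhere or nowhere. A sum of nonnegative $A$-slow functions is $A$-slow. The product of an $A$-slow and an $A'$-slow function is $(A+A')$-slow. If $f>0$ is $A$-slow, then $f^\rho$ is $(|\rho|+1)A$-slow.

Apply Fact \ref{fact:prep}. Let $\cG$ consist of the following functions, extended by zero:
\begin{itemize}
\item the indicator functions of the bases $S$;
\item for each graph, the functions $h(\cdot,\varphi(\cdot))$ with $h\in\cH$;
\item for each band, the coefficients $a_i$, the width $\varphi_2-\varphi_1$ if it is finite, and the distance from $\theta$ to the interval $(\varphi_1,\varphi_2)$.
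\end{itemize}
Consider the piece containing $(P(s_0),y_0)$. The whole path $P$ lies in its base. If the piece is a graph, take $y:=\varphi(P)$.

Suppose that the piece is a band with $\theta\leqslant\varphi_1$, the other case being symmetric. Take $y:=\varphi_1+\alpha(\varphi_2-\varphi_1)$, or $y:=\varphi_1+\alpha$ if $\varphi_2\equiv\infty$, where the constant $\alpha>0$ is determined by $y(s_0)=y_0$. Then $(P,y)$ stays in the band, and $y-\theta$ is positive and $A$-slow. Hence each $\psi_i$ is $c'A$-slow for a constant $c'$ depending only on $\cH$. As $\psi_1,\ldots,\psi_l$ are bounded, their first and second derivatives are bounded by fixed multiples of $A$ and $A^2$. The same then holds for $\Phi(\psi_1,\ldots,\psi_l)$, which is bounded away from zero. The rule for products completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:track}]
Let $\ell:=2^n$. On the space of $(P,y_1,\ldots,y_\ell)$ with $y_i\in\R^n$, let $\cH$ consist of the coordinates of $P$, of $y_i$, and of $y_i-y_j$, together with $1-\|y_i\|^2$, $h_0(y_i,P)$, and $h_1(y_i,P)$. The last two are extended by zero outside $B\times\Omega$. Applying Lemma \ref{lem:lift} $n\ell$ times gives a set $\cG$ on $\R^m$ and a constant $c$.

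Let $P$ be $(\cG,A)$-slow and let $L:=cA$. Given points $(\bar y_i,s_i)\in B\times[0,1]$, $i=1,\ldots,\ell$, we lift $P$ one coordinate at a time. This produces $C^2$ paths $y_i$ with $y_i(s_i)=\bar y_i$ such that $(P,y_1,\ldots,y_\ell)$ is $(\cH,L)$-slow. In particular, the $y_i$ stay in $B$, and
\begin{equation}\label{eq:paths}
\|y_i'\|\leqslant L\|y_i\|,\qquad\|y_i''\|\leqslant L^2\|y_i\|,\qquad\|y_i'-y_j'\|\leqslant L\|y_i-y_j\|.
\end{equation}

Write $h_i(y,s)$ for $h_i(y,P(s))$, and consider the compact convex sets
\[
K(y,s):=\big\{v\in\R^n:\|v\|\leqslant L\|y\|,\ \ |\partial_sh_i+\langle\nabla_yh_i,v\rangle|\leqslant L|h_i|\text{ for }i=0,1\big\}.
\]
By the chain rule, $v_i:=y_i'(s_i)$ belongs to $K(\bar y_i,s_i)$. So these sets are nonempty, and $K(0,s)=\{0\}$. The formula
\[
d\big((y,s),(\tilde y,\tilde s)\big):=\|y-\tilde y\|+\big|s\|y\|-\tilde s\|\tilde y\|\big|
\]
defines a metric on $(B\setminus\{0\})\times[0,1]$, and
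\[
\|y\|\,|s-\tilde s|\leqslant d\leqslant2\|y-\tilde y\|+\|y\|\,|s-\tilde s|.
\]
By \eqref{eq:paths} we have $\|y_j\|\leqslant\ee^L\|\bar y_j\|$ on $[0,1]$. Therefore
\begin{align*}
\|v_i-v_j\|&\leqslant L\|\bar y_i-y_j(s_i)\|+\|y_j'(s_i)-y_j'(s_j)\|\\
&\leqslant L\|\bar y_i-\bar y_j\|+2L^2\ee^L\|\bar y_j\|\,|s_i-s_j|\\
&\leqslant(L+2L^2\ee^L)\,d\big((\bar y_i,s_i),(\bar y_j,s_j)\big).
\end{align*}
Fact \ref{fact:selection} now gives a selection $Y(y,s)\in K(y,s)$ that is Lipschitz for $d$. Since $\|Y\|\leqslant L\|y\|$, the Lipschitz bound persists when we set $Y(0,s):=0$. From here on, constants depend only on $n$, $A$, and $L$.

Let $y$ be as in the statement and write $Y$ for $Y(y(s),s)$. This is a Lipschitz function of $s$, and $\|Y'\|\leqslant C_1(\|y\|+\|y'\|)$ almost everywhere. Let $W:=\kappa h_0+h_1$ and
\[
H:=\tfrac12\langle M(y'-Y),y'-Y\rangle+\|y\|^2+W+2\eta^2.
\]
Since $\|Y\|\leqslant L\|y\|$ and $h_1+2\eta^2\geqslant\max\{|h_1|,\eta^2\}$, the quantities $H$ and $E+\eta^2$ are bounded by constant multiples of each other. Almost everywhere,
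\begin{align*}
H'={}&\langle My''+\nabla_yW,\,y'-Y\rangle+\big(\partial_sW+\langle\nabla_yW,Y\rangle\big)\\
&-\langle MY',y'-Y\rangle+\tfrac12\langle M'(y'-Y),y'-Y\rangle+2\langle y,y'\rangle.
\end{align*}
The first term is at most a constant times $E+\eta^2$, by \eqref{eq:hyp}. The second is at most $L(\kappa h_0+|h_1|)$, because $Y\in K(y,s)$. The remaining ones are at most a constant times $\|y\|^2+\|y'\|^2$. Hence $H'\leqslant C_2H$, and Gronwall's inequality concludes the proof.
\end{proof}

\section{Construction of formal escape trajectories}\label{sec:formal}
We now prove Proposition \ref{prop:formal}. We first solve \eqref{eq:slice} in $\HH$ (Lemma \ref{lem:hahn}), and then show that the solution lies in $\LL$ (Lemma \ref{lem:leftfinite}).

For $\zeta\in\HH^{n-1}$ with $\|\zeta\|\leqslant1$, let
\[
V(\zeta):=\tfrac12-t^{-\mu}w(t,t\zeta).
\]
By Fact \ref{fact:hahn}, $V$ is lower semicontinuous, and the sum of $V$ and a quadratic polynomial attains its minimum on each ball $\|\zeta\|\leqslant r$. Call $z$ \emph{admissible} if $z$ and $u:=V(z)$ are infinitesimal. For such $z$, let $\gamma:=(t,tz)$, define $\sigma$ and $p$ by \eqref{eq:sigma} and \eqref{eq:p}, and let $q(z)$ consist of the last $n-1$ coordinates of $t^{1-\mu}p$.

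With $v:=(1,z+Dz)$ and $\varrho:=t^{-\mu}\sigma^2=(1-2u)/\langle G(\gamma)v,v\rangle$, equation \eqref{eq:p} reads
\[
t^{1-\mu}p=-\varrho\Big[G(\gamma)\Big(Dv+\Big(\frac\mu2+\frac{D\varrho}{2\varrho}\Big)v\Big)+t\,\Gamma_\gamma(v)\Big].
\]
Expanding $D\varrho$ by the chain rule and using $G(0)=I$, we obtain
\begin{equation}\label{eq:q}
q(z)=-a(D)z-R(t,X),\qquad a(\nu):=(\nu+1)(\nu+\mu/2),
\end{equation}
where $X:=(z,Dz,D^2z,u,Du)$. The map $R$ is analytic near the origin, with $R(0,0)=0$ and $\partial_XR(0,0)=0$. The polynomial $a$ is increasing on $[0,\infty)$, and we set $a(\infty):=\infty$.

By \eqref{eq:q}, $q(z)$ is infinitesimal. Moreover, if $z$ and $\zeta$ are admissible, and if $\zeta-z$ and $V(\zeta)-V(z)$ are $O(t^\nu)$, then
\begin{equation}\label{eq:gain}
\ord\big(q(\zeta)-q(z)+a(\nu)(\zeta-z)\big)>\nu .
\end{equation}
Indeed, $a(\nu)-a(D)$ annihilates the term of exponent $\nu$, and $\partial_XR$ is infinitesimal at infinitesimal arguments. In particular, $q(\zeta)-q(z)=O(t^\nu)$.

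Given real numbers $r\in(0,1]$ and $\lambda>0$, define
\begin{align*}
\Delta_z(\xi)&:=V(\xi)-V(z)-\langle q(z),\xi-z\rangle,\\
m_z(\lambda)&:=-\min_{\|\xi\|\leqslant r}\Big(\Delta_z(\xi)+\frac\lambda2\|\xi-z\|^2\Big)\geqslant0.
\end{align*}
After division by $t^\mu$, condition \eqref{eq:slice} says exactly that $m_z(\lambda)=0$.

\begin{lemma}\label{lem:hahn}
After an orthogonal change of coordinates, there are an admissible $z$ and real numbers $r\in(0,1]$ and $\lambda>0$ such that $m_z(\lambda)=0$.
\end{lemma}
\begin{proof}
Call a pair $(z,\nu)$, with $z$ admissible and $\nu\in(0,\infty]$, \emph{good} if $\ord m_z(\lambda)\geqslant2\nu$ for some real $\lambda\in(0,a(\nu))$. We seek a good pair with $\nu=\infty$. Write $(z,\nu)\prec(z',\nu')$ if $\nu<\nu'$ and both $z'-z$ and $V(z')-V(z)$ are $O(t^\nu)$. This is a strict partial order on good pairs. By Zorn's lemma, the following three steps suffice. All minimizations are over the ball of radius $r$.

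\emph{Step 1: a good pair exists.} Choose definably a maximizer of $w$ on each small sphere. Rotate the coordinates so that this curve is tangent to the positive first axis, and parametrize it as $(t,tz)$. By \eqref{eq:sphere}, $z$ is admissible, and there is a real constant $C$ such that
\[
V(\xi)\geqslant\tfrac12-\tfrac12(1+\|\xi\|^2)^{\mu/2}-Ct^\beta\qquad\text{for }\|\xi\|\leqslant1.
\]
Choose $\nu>0$ such that $t^\beta$, $z$, $V(z)$, and $q(z)$ are all $O(t^{2\nu})$. Since $a(0)=\mu/2$, we can choose $\lambda\in(\mu/2,a(\nu))$. Then fix $r\in(0,1]$ such that $(1+\|\xi\|^2)^{\mu/2}\leqslant1+\lambda\|\xi\|^2$ for $\|\xi\|\leqslant r$. It follows that $m_z(\lambda)=O(t^{2\nu})$.

\emph{Step 2: a good pair with $\nu<\infty$ is not maximal.} Let $\zeta$ minimize $\Delta_z+\frac{a(\nu)}2\|\cdot-z\|^2$. Then
\[
-m_z(\lambda)-\frac\lambda2\|\zeta-z\|^2\leqslant\Delta_z(\zeta)\leqslant-\frac{a(\nu)}2\|\zeta-z\|^2 .
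\]
As $\lambda<a(\nu)$, we get $\zeta-z=O(t^\nu)$ and $\Delta_z(\zeta)=O(t^{2\nu})$. Hence $V(\zeta)-V(z)=O(t^\nu)$, and $\zeta$ is admissible. By \eqref{eq:gain}, the vector $\varepsilon:=q(\zeta)-q(z)+a(\nu)(\zeta-z)$ has order $\nu'>\nu$. The minimality of $\zeta$ can be rewritten as
\[
\Delta_\zeta(\xi)\geqslant-\langle\varepsilon,\xi-\zeta\rangle-\frac{a(\nu)}2\|\xi-\zeta\|^2\qquad\text{for }\|\xi\|\leqslant r.
\]
For any real $\lambda'\in(a(\nu),a(\nu'))$, this gives $m_\zeta(\lambda')\leqslant\|\varepsilon\|^2/(2\lambda'-2a(\nu))$. So $(\zeta,\nu')$ is good and $(z,\nu)\prec(\zeta,\nu')$.

\emph{Step 3: chains have upper bounds.} A nonempty chain without a largest element has a cofinal increasing sequence $(z_i,\nu_i)$, with associated constants $\lambda_i<a(\nu_i)$. Let $\nu:=\lim\nu_i\in(0,\infty]$. For $j\geqslant i$, the terms of $z_j$, $q(z_j)$, and $V(z_j)$ below the exponent $\nu_i$ do not depend on $j$. Collecting these terms defines Hahn series $z^*$, $q^*$, $u^*$ that differ from $z_i$, $q(z_i)$, $V(z_i)$ by $O(t^{\nu_i})$ for every $i$.

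If $\nu<\infty$, let $\zeta$ minimize $V-\langle q^*,\cdot\rangle+\frac{a(\nu)}2\|\cdot-z^*\|^2$, and let $d_i:=\|\zeta-z_i\|$. Comparing $\zeta$ with $z_i$ gives
\[
-m_{z_i}(\lambda_i)-\frac{\lambda_i}2d_i^2\leqslant\Delta_{z_i}(\zeta)\leqslant-\frac{a(\nu)}2d_i^2+O(t^{\nu_i})\,d_i .
\]
Thus $d_i=O(t^{\nu_i})$ and $\Delta_{z_i}(\zeta)=O(t^{2\nu_i})$.

If $\nu=\infty$, let $\zeta:=z^*=\lim z_i$. Lower semicontinuity gives $V(\zeta)\leqslant u^*$. The left inequality in the last display still holds, and it gives $V(\zeta)\geqslant u^*$ in the limit. Thus $V(\zeta)=u^*$ and $\Delta_{z_i}(\zeta)=O(t^{\nu_i})$.

In both cases $\zeta$ is admissible, and $\zeta-z_i$, $V(\zeta)-V(z_i)$, and $q(\zeta)-q(z_i)$ are $O(t^{\nu_i})$. We have the identity
\[
\Delta_\zeta(\xi)=\Delta_{z_i}(\xi)-\Delta_{z_i}(\zeta)-\langle q(\zeta)-q(z_i),\xi-\zeta\rangle .
\]
Since $\lambda_i<a(\nu_i)$, Young's inequality yields $m_\zeta(a(\nu_i))\leqslant\Delta_{z_i}(\zeta)+O(t^{2\nu_i})$. Consequently,
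\begin{equation}\label{eq:liminf}
\liminf_{i\to\infty}\ \ord m_\zeta(a(\nu_i))\geqslant2\nu .
\end{equation}

Finally, $m_\zeta(\lambda)$ is a definable function of $(t,\zeta,q(\zeta),\lambda)$. Apply Fact \ref{fact:prep} with $\lambda$ as the last variable. On each band, $\ord m_\zeta(\lambda)$ is determined by $\ord(\lambda-\theta)$ for a fixed $\theta\in\HH$, and the latter takes at most two values as $\lambda$ ranges over $\R$. Hence $\ord m_\zeta(\lambda)$ takes finitely many values for real $\lambda$. By \eqref{eq:liminf}, $\ord m_\zeta(a(\nu_i))\geqslant2\nu$ for some $i$. As $a(\nu_i)<a(\nu)$, the pair $(\zeta,\nu)$ is good, and it is an upper bound of the chain.
\end{proof}

It remains to rule out an accumulation of exponents. Fix a real $\alpha>0$. Let $\cF$ be the set of series with finitely many terms below $\alpha$. Let $\cE$ be the set of series with finitely many terms below each $\nu<\alpha$. These are real vector spaces, stable under $D$, and $\PP\subset\cF\subset\cE$. The product of two infinitesimal elements of $\cE$ lies in $\cF$. For $s\in\HH^d$ and $\nu\in\mathbb{Q}\cap(0,\alpha)$, we call the convex set $\{\xi\in\HH^d:\ord(\xi-s)\geqslant\nu\}$ a \emph{large ball} around $s$. Large balls around $s$ are nested.

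\begin{lemma}\label{lem:linear}
Let $s\in\cE^d$. Let $\varphi$ be a function, definable with parameters in $\PP$, that is Lipschitz with a real constant on a large ball around $s$. Then $\varphi(s)\in\cF+\R s_1+\cdots+\R s_d$.
\end{lemma}
\begin{proof}
We prove the lemma by induction on $d$, together with the following assertion.
\begin{itemize}
\item[$(*)$] Suppose that $s_1,\ldots,s_d$ are linearly independent modulo $\cF$. If $S\subset\HH^d$ is definable with parameters in $\PP$ and has empty interior, then $S$ misses some large ball around $s$.
\end{itemize}
Both are clear for $d=0$. Let $d\geqslant1$.

We first prove $(*)$. Decompose $S$ into $C^1$ cells. Split the hypersurfaces according to a largest coordinate of their normal, and decompose again with that coordinate last. Up to a permutation of coordinates, each resulting piece either has dimension at most $d-2$, or is the graph of a $C^1$ function $\psi$ on an open subset of $\HH^{d-1}$ whose partial derivatives are bounded by $1$. Write $s=(s',s_d)$. For a piece of the first kind, apply $(*)$ in dimension $d-1$ to its projection.

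For a graph, some large ball around $s'$ misses the boundary of the domain of $\psi$, by the same induction hypothesis. Being convex, this ball is disjoint from the domain or contained in it. In the former case we are done. In the latter, $\psi$ is Lipschitz on the ball, so that $\psi(s')\in\cF+\R s_1+\cdots+\R s_{d-1}$. By independence, $s_d-\psi(s')\notin\cF$, and therefore $\ord(s_d-\psi(s'))<\alpha$. Since $\psi$ is Lipschitz, its graph misses some large ball around $s$. This proves $(*)$.

We now prove the lemma. Suppose that the $s_i$ are dependent modulo $\cF$. After a real linear change of coordinates, $s_d\in\cF$. Replacing $s_d$ by its truncation below $\alpha$, which belongs to $\PP$, changes $\varphi(s)$ by $O(t^\alpha)$. The induction hypothesis then applies to the remaining variables.

Suppose that the $s_i$ are independent modulo $\cF$. By $(*)$ there is a large ball, of exponent $\nu$, on which $\varphi$ is Lipschitz and $C^3$, and on which each partial derivative of order two or three has constant sign. Then $|\partial_i\partial_j\varphi|$ is monotone in the $i$th variable. From any point of the ball, move a distance $t^\nu$ along the $i$th axis in a direction in which this quantity does not decrease. As $\partial_j\varphi$ is bounded by a real constant, the mean value theorem gives $\partial_i\partial_j\varphi=O(t^{-\nu})$. Let $s^\circ\in\PP^d$ be the truncation of $s$ below $(\alpha+\nu)/2$. By Taylor's formula,
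\[
\varphi(s)=\varphi(s^\circ)+\langle\nabla\varphi(s^\circ),s-s^\circ\rangle+O(t^\alpha).
\]
Here $\varphi(s^\circ)\in\PP$, and $\nabla\varphi(s^\circ)$ is the sum of a real vector $c$ and an infinitesimal element of $\PP^d$. Hence $\varphi(s)-\langle c,s\rangle\in\cF$.
\end{proof}

\begin{lemma}\label{lem:leftfinite}
If $z$ is admissible and $m_z(\lambda)=0$ for a real $\lambda>0$, then $z\in\LL^{n-1}$ and $u:=V(z)\in\LL$.
\end{lemma}
\begin{proof}
Suppose not. The union of the supports of $z$ and $u$ is well ordered and has a least accumulation point $\alpha\in(0,\infty)$. For this $\alpha$, the components of $(z,u)$ all lie in $\cE$, but not all lie in $\cF$.

Consider the pairs $(\zeta,g)$ with $\|\zeta\|\leqslant r$ and $\|g\|\leqslant1$ such that
\[
V(\xi)\geqslant V(\zeta)+\langle g,\xi-\zeta\rangle-\frac\lambda2\|\xi-\zeta\|^2\qquad\text{for all }\|\xi\|\leqslant r.
\]
They form a set that is definable with the parameter $t$ and contains $(z,q(z))$. For two such pairs, the two inequalities give
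\[
\langle g-\tilde g,\zeta-\tilde\zeta\rangle\geqslant-\lambda\|\zeta-\tilde\zeta\|^2,\qquad|V(\zeta)-V(\tilde\zeta)|\leqslant(1+\lambda)\|\zeta-\tilde\zeta\|.
\]
As in Minty's parametrization \cite{minty}, $\zeta$ and $V(\zeta)$ are therefore Lipschitz functions of $g+(\lambda+1)\zeta$, with the real constant $L:=1+\lambda$. Each component $\varphi$ of these functions extends to a definable Lipschitz function on $\HH^{n-1}$, by the formula $\inf_\xi(\varphi(\xi)+L\|\cdot-\xi\|)$.

Let $s:=q(z)+(\lambda+1)z$. In the Taylor series of $R(t,X)$, only finitely many monomials have order less than $\alpha$. Each of them is a real multiple of $t$ or of a product of at least two infinitesimal elements of $\cE$. So $R(t,X)\in\cF^{n-1}$, and \eqref{eq:q} gives
\[
s\equiv(\lambda+1-a(D))z\pmod{\cF}.
\]
In particular $s\in\cE^{n-1}$. By Lemma \ref{lem:linear}, there are a real matrix $Q$ and a real vector $c$ such that $z\equiv Qs$ and $u\equiv\langle c,s\rangle$ modulo $\cF$. For all but finitely many $\nu<\alpha$, the coefficient $z_\nu$ of $t^\nu$ in $z$ thus satisfies
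\[
z_\nu=(\lambda+1-a(\nu))\,Qz_\nu .
\]
The matrix $Q$ has finitely many eigenvalues, and $a$ is injective on $(0,\infty)$. Hence $z_\nu=0$ for all but finitely many $\nu<\alpha$. The components of $z$, then of $s$, and then $u$ lie in $\cF$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:formal}]
Let $z$ be given by Lemma \ref{lem:hahn}. Then $\gamma:=(t,tz)$ satisfies \eqref{eq:slice}, and Lemma \ref{lem:leftfinite} gives the remaining requirements of Definition \ref{def:escape}.
\end{proof}

We end with an example of Definition \ref{def:escape}. Let $n=3$, $G=I$, and
\[
U(x):=\big(x_3^2-(x_2-x_1^2)^3(2x_1^2-x_2)^3\big)^2 .
\]
The set $Z$ consists of two sheets over the horn $x_1^2\leqslant x_2\leqslant2x_1^2$, glued along two cuspidal edges. Along the edge $\gamma=(t,t^2,0)$ we have $p=(4t,-2,0)/(1+4t^2)^2$. Thus $\langle p,x-\gamma\rangle\leqslant0$ for all $x\in Z$ with $x_1=t$, and $\gamma$ is a formal escape trajectory. A particle of small energy is pressed against this edge and slides along it away from the origin. The other edge $(t,2t^2,0)$ violates \eqref{eq:slice}, so not every curve of minimizers qualifies.

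\begin{thebibliography}{99}\small
\bibitem{arnold} V. I. Arnold. \emph{Arnold's Problems}. Springer and PHASIS, 2004.
\bibitem{brenier} Y. Brenier. Convergence of the Vlasov--Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25, 2000.
\bibitem{burgos} J. M. Burgos. A proof of the Palamodov's total instability conjecture. arXiv preprint.
\bibitem{bmp} J. M. Burgos, E. Maderna, and M. Paternain. On the Lyapunov instability in Newtonian dynamics. \emph{Nonlinearity} 34, 2021.
\bibitem{bp} J. M. Burgos and M. Paternain. On the Lyapunov instability in Lagrangian dynamics. \emph{Proc. Amer. Math. Soc.} 150, 2022.
\bibitem{chetaev} N. G. Chetaev. \emph{The Stability of Motion}. Pergamon, 1961.
\bibitem{vdd} L. van den Dries. \emph{Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.
\bibitem{dmm} L. van den Dries, A. Macintyre, and D. Marker. The elementary theory of restricted analytic fields with exponentiation. \emph{Ann. of Math.} 140, 1994.
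\bibitem{dm} L. van den Dries and C. Miller. Geometric categories and o-minimal structures. \emph{Duke Math. J.} 84, 1996.
\bibitem{fs} C. Fefferman and P. Shvartsman. Sharp finiteness principles for Lipschitz selections. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem{gs} D. Yu. Grigoriev and M. F. Singer. Solving ordinary differential equations in terms of series with real exponents. \emph{Trans. Amer. Math. Soc.} 327, 1991.
\bibitem{hagedorn} P. Hagedorn. Die Umkehrung der Stabilit\"atss\"atze von Lagrange--Dirichlet und Routh. \emph{Arch. Rational Mech. Anal.} 42, 1971.
\bibitem{joszlai} C. Josz and L. Lai. Global stability of first-order methods for coercive tame functions. arXiv:2308.00899, 2023.
\bibitem{kozlov} V. V. Kozlov. A conjecture on the existence of asymptotic motions in classical mechanics. \emph{Funct. Anal. Appl.} 16, 1982.
\bibitem{kp} V. V. Kozlov and V. P. Palamodov. On asymptotic solutions of the equations of classical mechanics. \emph{Dokl. Akad. Nauk SSSR} 263, 1982.
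\bibitem{laloy} M. Laloy and K. Peiffer. On the instability of equilibrium when the potential has a non-strict local minimum. \emph{Arch. Rational Mech. Anal.} 78, 1982.
\bibitem{lr} J.-M. Lion and J.-P. Rolin. Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles. \emph{Ann. Inst. Fourier} 47, 1997.
\bibitem{lyapunov} A. M. Lyapunov. \emph{The General Problem of the Stability of Motion}. Kharkov, 1892.
\bibitem{mr} M. Matusinski and J.-P. Rolin. Generalised power series solutions of sub-analytic differential equations. \emph{C. R. Math. Acad. Sci. Paris} 342, 2006.
\bibitem{miller} D. J. Miller. A preparation theorem for Weierstrass systems. \emph{Trans. Amer. Math. Soc.} 358, 2006.
\bibitem{minty} G. J. Minty. Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.} 29, 1962.
\bibitem{pal95} V. P. Palamodov. Stability of motion and algebraic geometry. \emph{Amer. Math. Soc. Transl. Ser. 2} 168, 1995.
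\bibitem{pal20} V. P. Palamodov. On inversion of the Lagrange--Dirichlet theorem and instability of conservative systems. \emph{Russian Math. Surveys} 75, 2020.
\bibitem{parusinski} A. Parusi\'nski. Lipschitz stratification of subanalytic sets. \emph{Ann. Sci. \'Ecole Norm. Sup.} 27, 1994.
\bibitem{rubin} H. Rubin and P. Ungar. Motion under a strong constraining force. \emph{Comm. Pure Appl. Math.} 10, 1957.
\bibitem{takens} F. Takens. Motion under the influence of a strong constraining force. In \emph{Global Theory of Dynamical Systems}, Lecture Notes in Math. 819, Springer, 1980.
\bibitem{wintner} A. Wintner. \emph{The Analytical Foundations of Celestial Mechanics}. Princeton University Press, 1941.
\end{thebibliography}
\end{document}
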